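\documentclass[a4paper,oneside]{book}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Tors}{\operatorname{Tors}}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{chapter}

\begin{document}
\frontmatter
\title{Symplectic Cobordism in Large Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.}
We determine the symplectic cobordism groups $MSp_d$ up to a summand whose length is smaller than the partition number $p(\lfloor d/4\rfloor)$ by every power of $d$. Apart from this summand, the torsion consists of copies of $\Z/2$ in dimensions $4n+1$ and $4n+2$. Their number, about $p(n)/2$ in each case, is given by an explicit formula. Ray's conjecture on $KO$-characteristic numbers, which is false as stated, holds up to an error of the same size.

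\medskip
{\footnotesize {\it Key words and phrases}. Symplectic cobordism ring, Adams--Novikov spectral sequence, two-valued formal group, partition function.}

\tableofcontents
\mainmatter

\chapter*{Introduction}
\addcontentsline{toc}{chapter}{Introduction}

By the end of the 1960s the cobordism groups of unoriented, oriented, unitary, special unitary and spin manifolds were known in all dimensions. For example, the torsion of $MSU_*$ is a sum of $p(k)$ copies of $\Z/2$ in each of the dimensions $8k+1$ and $8k+2$, where $p$ is the partition function \cite{CF}. The symplectic case, raised by J.~Milnor \cite{Mi}, has no such answer. S.~P.~Novikov \cite{N} showed that $MSp_*[\frac12]$ is polynomial on one generator in each positive dimension divisible by four. So $MSp_{4n}$ has rank $p(n)$, the other groups are finite, and all torsion is $2$-primary.

N.~Ray \cite{R1} found an infinite family of elements of order two, $\theta_1\in MSp_1$ and $\Phi_i=\theta_{2i}\in MSp_{8i-3}$. He conjectured \cite{R2} that $KO$-theory decides symplectic cobordism, in the sense that the Hurewicz map $MSp_d\to KO_d(MSp)$ is a split monomorphism. This fails in dimension $31$; see \cite{Ok}, where the failure is attributed to D.~M.~Segal, and \cite{V1}. S.~O.~Kochman \cite{K} computed the first hundred groups with the Adams spectral sequence. V.~V.~Vershinin used the Adams--Novikov spectral sequence \cite{V1}, and proved that the torsion disappears when $\theta_1,\Phi_1,\Phi_2,\Phi_4,\dots$ are admitted as singularities \cite{V2}. B.~I.~Botvinnik \cite{Bo} developed this into a geometric resolution. Another approach, through two-valued formal groups, is due to V.~M.~Buchstaber \cite{Bu}; see \cite{BuK} for recent work. Products of Ray's elements were studied in \cite{GR,Bak}, and their $v_1$-periodic nature in \cite{Ba}.

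A.~L.~Anisimov and Vershinin \cite{AV} presented $MSp_*$ through dimension $51$ and constructed elements of order four starting in dimension $103$. Botvinnik and Kochman \cite{BK1,BK2} found elements of every order $2^k$. These results leave little hope for an exact formula. They do not say how large the groups are, or whether the complicated elements are the rule or the exception.

We answer both questions. Put
\[
\tilde p(x)=\frac1{2\pi\sqrt2}\,\frac d{dx}\,
\frac{\exp\bigl(\pi\sqrt{2/3}\,\sqrt{x-1/24}\,\bigr)}{\sqrt{x-1/24}},
\qquad
\Psi(w)=\sum_{i=1}^{w-2}(-1)^{i-1}\,\tilde p\Bigl(\frac{w-i}2\Bigr).
\]
By the theorem of Hardy and Ramanujan \cite{HR}, $p(n)=\tilde p(n)(1+O(e^{-c\sqrt n}))$ for some $c>0$. Call a sequence of numbers, indexed by the dimension $d$, \emph{negligible} if it is $O(d^{-A}p(\lfloor d/4\rfloor))$ for every $A$. Call a sequence of finite $2$-groups $T_d$ negligible if the lengths $\log_2|T_d|$ are negligible.

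\medskip
\noindent{\bf Main Theorem.} {\it
(i) There is a negligible sequence of finite $2$-groups $T_d$ such that
\begin{align*}
MSp_{4n}&\cong\Z^{p(n)}\oplus T_{4n},&
MSp_{4n+1}&\cong(\Z/2)^{\beta_{4n+1}}\oplus T_{4n+1},\\
MSp_{4n+3}&\cong T_{4n+3},&
MSp_{4n+2}&\cong(\Z/2)^{\beta_{4n+2}}\oplus T_{4n+2},
\end{align*}
where $\beta_{4n+1}-\Psi(2n+1)$ and $\beta_{4n+2}-\Psi(2n+2)$ are negligible. In particular
\[
\beta_{4n+1}=\tfrac12\tilde p(n+\tfrac14)\bigl(1+O(\tfrac1n)\bigr),\qquad
\beta_{4n+2}=\tfrac12\tilde p(n+\tfrac34)\bigl(1+O(\tfrac1n)\bigr).
\]

(ii) The kernel of $MSp_d\to KO_d(MSp)$ is negligible, and so is the $2$-primary torsion of the cokernel of $MSp_{4n}\to KO_{4n}(MSp)$.

(iii) The $2$-primary torsion of the cokernel of $MSp_{4n}\to MU_{4n}$ has length $\Psi(2n+1)$, up to a negligible error.
}
\medskip

Thus the torsion of $MSp_*$ is as large as its free part, in contrast with $MSU_*$. Almost all of it has order two and is detected by $KO$-characteristic numbers. The theorem does not identify the groups $T_d$, which contain all cyclic summands of order four or more. The formula is already close to the values computed in \cite{AV}; see Table~1 at the end. We also prove that Adams--Novikov filtrations and lengths of differentials in dimension $d$ are less than $2\log_2(d+3)$ (Theorem~\ref{logbound}).

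The proof uses certain classes $z_1,z_2,\dots$ on the zero line of the Adams--Novikov spectral sequence. After multiplication by a small power of any one of them, the spectral sequence behaves like that of $KO$. The deviation from this pattern is therefore killed by small powers of all the $z_j$. We show that each $z_j$ then reduces its size by a factor of about $\sqrt d$.

Chapter~1 expresses Ray's elements through the two-valued formal group. Chapter~2 treats the initial term of the spectral sequence. The resolution used there is an algebraic form of the constructions in \cite{V2,Bo}. Chapter~3 gives a formula for $d_3$ and bounds the higher differentials; no earlier result on products of Ray's elements is used. Chapter~4 converts annihilation by the $z_j$ into estimates of size. Chapter~5 proves the Main Theorem.

\chapter{Ray's elements and the two-valued formal group}

\section{Preliminary information}

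From now on everything is localized at $2$. The \emph{weight} of an element is half its topological degree, and $M[w]$ is $M$ with weights raised by $w$. Put $H=MU_*(MSp)$ and $\bar H=H/2$.

Let $x$ be the complex orientation, $F$ its formal group law, $\ell(x)$ the logarithm and $\bar x$ the inverse series. Let $L$ be the tautological line bundle over $\mathbb CP^\infty$. With a suitable sign, the symplectic Euler class of $L\oplus\bar L$ is a series
\[
y=g(-x\bar x)=x^2+\cdots,\qquad g(\omega)=\omega+b_1\omega^2+b_2\omega^3+\cdots,
\]
and $H=MU_*[b_1,b_2,\dots]$. So $H$ represents pairs $(F,y)$ of this form. The ring $\Gamma=\pi_*(MU\wedge MU\wedge MSp)$ represents strict isomorphisms $t:F\to F'$ with $y=y'\circ t$. Comodules are graded comodules over the Hopf algebroid $(H,\Gamma)$, and their tensor products are taken over $H$. We write $\Ext^{s,w}(M)$ for the cohomology of $M$ in degree $s$ and weight $w$.

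The initial term of the Adams--Novikov spectral sequence is $E^{s,w}=\Ext^{s,w}(H)$, and it contributes to $MSp_{2w-s}$. Even differentials vanish, and $d_3$ maps $E^{s,w}$ to $E^{s+3,w+1}$. We write $E^s=\bigoplus_wE^{s,w}$ and $Z^{s,w}=E^{s,w}\cap\ker d_3$. The ring $E^0$ of primitives is a pure subgroup of $H$. It vanishes in odd weights and has rank $p(n)$ in weight $2n$. For $s>0$ the groups $E^{s,w}$ are finite.

\section{Cocycles for Ray's elements}

The ring $H[[x]]$ is free over $H[[y]]$ on $1$ and $x$. The series fixed by $x\mapsto\bar x$ are those of $H[[y]]$. If $A(y)+B(y)x$ changes sign, then $2A+(x+\bar x)B=0$. Since $x+\bar x\ne0$ in the domain $\bar H[[y]]$, the series $B$ is divisible by $2$. So the series that change sign form $(x-\bar x)H[[y]]$. The same holds in the presence of further variables.

The series $\delta=dy/d\ell=2x+\cdots$ is integral and changes sign. Hence $\delta=\nu(y)(x-\bar x)$ with $\nu(0)=1$. Put $\sigma=\nu(y)x$ and $\alpha(y)=\sigma+\bar\sigma=\sum_{m\ge1}\alpha_my^m$. Then $\alpha_m$ has weight $2m-1$, and
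\begin{equation}\label{delta}
\delta=2\sigma-\alpha(y),\qquad \delta^2=\alpha(y)^2-4\sigma\bar\sigma .
\end{equation}
A strict isomorphism changes neither $y$ nor $\delta$. Marking its source and target by $L$ and $R$, we obtain
\begin{equation}\label{cocycle}
r(y)=\sum_m r_my^m:=\tfrac12\bigl(\alpha^R(y)-\alpha^L(y)\bigr)=\sigma^R-\sigma^L\in\Gamma[[y]].
\end{equation}
So the reduction $\bar\alpha_m\in\bar H$ is primitive, and the cocycle $r_m$ represents its Bockstein. For $j\ge0$ put
\[
w_j=2^{j+1}-1,\qquad a_j=\bar\alpha_{2^j},\qquad u_j=[r_{2^j}]\in E^{1,w_j}.
\]
Thus $2u_j=0$. Our $u_j$ corresponds to $U_{j+1}$ in \cite{AV}.

\begin{lemma}\label{ray}
a) The $a_j$ are part of a system of polynomial generators of $\bar H$. Modulo $(a_0,\dots,a_{j-1})$ we have $\bar\alpha_m\equiv0$ for $m<2^j$, and $\bar x\equiv x+a_jx^{2^{j+1}}+\cdots$.

b) The class $u_j$ is a permanent cycle, the projection of Ray's element $\theta_{2^j}$.
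\end{lemma}

\begin{proof}
a) Let $v_i$ be the coefficient of $x^{2^i}$ in $[2](x)$. These are part of a system of polynomial generators of $MU_*$. The series $\delta$, $x-\bar x$ and $[2](x)=x-_F\bar x$ differ by units. Modulo $(2,v_1,\dots,v_j)$ each of them equals $v_{j+1}x^{2^{j+1}}+\cdots$. Hence $a_j\equiv v_{j+1}$ modulo this ideal, and all assertions follow by induction.

b) Let $\lambda$ be the nontrivial real line bundle over $\mathbb RP^2$. Tensor it with the tautological quaternionic line bundle. The Euler class of the result over $\mathbb RP^2\times\mathbb HP^\infty$ is $y+\sum\hat\theta_my^m$, where
\[
\hat\theta_m\in\widetilde{MSp}{}^{4-4m}(\mathbb RP^2)=\pi_{4m-2}(MSp/2).
\]
By definition $\theta_m$ is the restriction of $\hat\theta_m$ to $\mathbb RP^1$, that is, its Bockstein. Over $\mathbb RP^2\times\mathbb CP^\infty$ the Euler class becomes $y(x+_Fx')=y+x'\delta$, where $x'=c_1(\lambda\otimes\mathbb C)$. So the Hurewicz image of $\hat\theta_m$ is $\bar\alpha_m$. Now apply the geometric boundary theorem \cite[2.3.4]{Rav}.
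\end{proof}

\section{Primitive elements}

Put $y_i=y(x_i)$ and $y_\pm=y(x_1\pm_Fx_2)$. The series $\Theta_1=y_++y_-$ and $\Theta_2=y_+y_-$ lie in $H[[y_1,y_2]]$ and define the two-valued formal group \cite{Bu}. The difference $y_+-y_-=4x_1x_2+\cdots$ changes sign in each variable. So it equals $\delta(x_1)\delta(x_2)U(y_1,y_2)$ with $U(0,0)=1$. Strict isomorphisms do not change $\Theta_1$, $\Theta_2$, $U$ or $\delta^2$, so the coefficients of these series lie in $E^0$. We have
\begin{equation}\label{theta}
\Theta_1\equiv U\,\alpha(y_1)\alpha(y_2)\pmod2,\qquad
\Theta_2=(y_1-y_2)^2+\text{higher terms}.
\end{equation}

\begin{lemma}\label{prim}
There are homogeneous $\Delta_{m,n},\zeta_j\in E^0$ with $\Delta_{m,n}\equiv\alpha_m\alpha_n\pmod2$ and $\zeta_j\equiv\alpha_{2^j}^2\pmod4$.
\end{lemma}

\begin{proof}
Take for $\Delta_{m,n}$ the coefficients of $\Theta_1/U$. By (\ref{delta}), the coefficient of $y^{2m}$ in $\delta^2$ is congruent to $\alpha_m^2+2\sum_{0<i<m}\Delta_{i,2m-i}$ modulo $4$. Subtract the sum and put $m=2^j$.
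\end{proof}

\chapter{The initial term of the Adams--Novikov spectral sequence}

\section{Two restriction homomorphisms}

Over $\bar H$ the series $\bar x$ is a strict automorphism of $(F,y)$ of order two. Evaluating cobar cochains on it gives a ring homomorphism
\[
\rho:E^{s,w}\longrightarrow H^s(\Z/2;\bar H^w)=\bar H^w .
\]
On $E^0$ it is reduction modulo $2$. By (\ref{cocycle}) it takes $r(y)$ to $\bar\sigma-\sigma\equiv\alpha(y)$. Hence $\rho(u_j)=a_j$.

Let $\Lambda=\F_2[t_1,t_2,\dots]/(t_1^2,t_2^2,\dots)$. The series $t(x)=x+\sum t_ix^{2^i}$ is an automorphism of the additive group with $y=x^2$. It defines a map of Hopf algebroids $(H,\Gamma)\to(\F_2,\Lambda)$, which takes $r(y)$ to $t(x)-x=\sum_jt_{j+1}y^{2^j}$. We obtain a ring homomorphism
\[
\res:E\longrightarrow\Ext_\Lambda(\F_2,\F_2)=\F_2[u_0,u_1,\dots],\qquad\res(u_j)=u_j .
\]

\begin{lemma}\label{devissage}
There is a quotient comodule algebra $\mathcal O$ of $\bar H$ with the following properties.

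a) $\Ext(M\otimes\mathcal O)=\Ext_\Lambda(\F_2,M\otimes\F_2)$ for every comodule $M$.

b) For each $w$, the comodule $\bar H$ is built by finitely many extensions from comodules $\mathcal O[w']$ with $w'\ge0$ and comodules that vanish in weights $\le w$.
\end{lemma}

\begin{proof}
We may replace $MU$ by $BP$, which gives an equivalent category of comodules. Let $P=\F_2[t_1,t_2,\dots]$ be the quotient of $BP_*BP$ by $(2,v_1,v_2,\dots)$. The coaction followed by the augmentation is a map of comodule algebras $\bar H\to P$. It classifies the additive group with $y=t(x)^2$, where $t$ is the universal strict automorphism or its inverse. So its image is $\mathcal O=\F_2[t_1^2,t_2^2,\dots]$.

Now $P$ is free over $\mathcal O$ and $P\otimes_{\mathcal O}\F_2=\Lambda$. Hence $\mathcal O$-modules in $P$-comodules are equivalent to $\Lambda$-comodules, by $M\mapsto M\otimes_{\mathcal O}\F_2$ and $W\mapsto P\,\square_\Lambda W$. Change of rings gives a).

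Let $\mathfrak m$ be the kernel of $\bar H\to\mathcal O$. The ideal $\mathfrak m^i$ vanishes in weights below $i$. Each $\mathfrak m^i/\mathfrak m^{i+1}$ corresponds to a $\Lambda$-comodule of finite type, and filtering this by weight gives trivial quotients. This proves b).
\end{proof}

\section{A resolution}

Let $h_j$ be a primitive variable of weight $w_j$. Inside $(H\otimes\Q)[h_j]/(h_j^2-\zeta_j)$ put
\[
e_j=\tfrac12(h_j+\alpha_{2^j}),\qquad V_j=H\oplus He_j .
\]
By Lemma~\ref{prim}, $e_j^2=\alpha_{2^j}e_j+\frac14(\zeta_j-\alpha_{2^j}^2)$ lies in $V_j$. By (\ref{cocycle}), $V_j$ is a subcomodule. So it is a comodule algebra, and there is an exact sequence
\begin{equation}\label{ses}
0\to H\to V_j\to H[w_j]\to0
\end{equation}
whose connecting homomorphism is multiplication by $u_j$. Put $V=\bigotimes_{j\ge0}V_j$ and $V_{\le k}=\bigotimes_{j\le k}V_j$. These two comodules agree in weights below $w_{k+1}$. Let $\Omega=\Ext^0(V)$.

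\begin{lemma}\label{resolution}
We have $\Ext^s(V)=0$ for $s>0$. The groups $E^s$ are the cohomology of a complex of $E^0$-modules $K=\Omega\otimes_\Z\Z[u_0,u_1,\dots]$, where $u_j$ has bidegree $(1,w_j)$.
\end{lemma}

\begin{proof}
The $\Lambda$-comodule $V\otimes\F_2$ is isomorphic to $\Lambda$. By Lemma~\ref{devissage}, $V/2$ has no higher cohomology. Neither has $V$, since its cohomology groups are finitely generated in each bidegree.

Splicing copies of (\ref{ses}) gives a resolution $V_j\to V_j[w_j]\to V_j[2w_j]\to\cdots$ of $H$, split over $H$. The tensor product over all $j$ is a resolution of $H$ by sums of shifts of $V$. Apply $\Ext^0$.
\end{proof}

\section{Multiplication by Ray's elements}

\begin{lemma}\label{retract}
For $k\ge j$ there is a comodule map $V_{\le k}\to V_j$, raising weights by $2kw_j$, whose restriction to $V_j$ is multiplication by $\zeta_j^k$.
\end{lemma}

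\begin{proof}
For $m\ne j$ define a $V_j$-linear map $V_j\otimes V_m\to V_j$ by $1\mapsto h_j$ and $h_m\mapsto\Delta_{2^j,2^m}$. Rationally it is a comodule map, because all these elements are primitive. It is integral, because
\[
e_m\mapsto\alpha_{2^m}e_j+\tfrac12\bigl(\Delta_{2^j,2^m}-\alpha_{2^j}\alpha_{2^m}\bigr).
\]
Take the tensor product over $V_j$ of these $k$ maps and multiply by $h_j^k$.
\end{proof}

\begin{theorem}\label{chart}
Fix $j\ge0$. There is a constant $C$ such that the following holds for $s\ge1$, $\xi\in E^{s,w}$ and $N\ge Cs\log_2(s+w+2)$.

a) $\zeta_j^N\xi\in u_j^sE^0$, and the annihilator of $u_j^s$ in $E^0$ is $2E^0$.

b) If $\rho(\xi)=0$, then $\zeta_j^N\xi=0$. This is the case whenever $w\not\equiv s\pmod2$.

c) If $w<w_{k+1}$, then $2^{k+1}\xi=0$.
\end{theorem}

\begin{proof}
Let $k\ge j$. By Lemmas \ref{resolution} and \ref{retract}, $\zeta_j^k$ kills $\Ext^{s}(V_j)$ for $s\geq1$ in weights below $w_{k+1}$. By (\ref{ses}) it kills the cokernel of $u_j:E^{s-1}\to E^s$ in these weights. Choose $k=O(\log(s+w+2))$ with $w+2skw_j<w_{k+1}$, and apply this $s$ times. We get $\zeta_j^{sk}\xi=u_j^sf$ with $f\in E^0$.

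Since $\rho(u_j^sf)=a_j^s\rho(f)$ and $\bar H$ is a domain, $\rho(u_j^sf)$ vanishes only if $f\in2E^0$. In that case $u_j^sf=0$. If $w\not\equiv s$, then $f$ has odd weight, so $f=0$ and $\rho(\xi)=0$. This proves a) and b).

The traces $V_m\to H$, given by $1\mapsto2$ and $h_m\mapsto0$, define a comodule map $V_{\le k}\to H$ that restricts to $2^{k+1}$ on $H$. This proves c).
\end{proof}

By part b), a power of $\zeta_j$ kills $2d_3\zeta_j$. So all sufficiently large even powers of $\zeta_j$ are $d_3$-cycles. Fix a positive even power $z_j$ of $\zeta_j$ such that $z_j\zeta_j^{2i}$ is a $d_3$-cycle for every $i\ge0$.

\begin{definition}
A bigraded $\Z_{(2)}[z_j]$-module $M$, vanishing for $s<0$ and for $w<0$, is \emph{$j$-null} if there is a constant $C$ such that $z_j^NM^{s,w}=0$ whenever $N\ge C(s+\log_2(w+2))^C$.
\end{definition}

The $j$-null modules are closed under submodules, quotients and extensions. By Theorem~\ref{chart}, the kernel of $\rho$ on $\bigoplus_{s\ge1}E^s$ is $j$-null, and so is $\bigoplus_{s\ge1}E^s/u_j^sE^0$.

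\chapter{Differentials of the Adams--Novikov spectral sequence}

\section{Comparison with $KO$-theory}

Let $v$ be the Bott class, and let
\[
\varphi:H\to KU_*(MSp)=\Z_{(2)}[v^{\pm1},b_1,b_2,\dots]
\]
be induced by the Todd genus. By the Hattori--Stong theorem \cite{Ha,St}, the Hurewicz map $H\to KU_*(MU\wedge MSp)$ is a split monomorphism of abelian groups. On primitive elements of $H$, $\bar H$ or $H\otimes\Q$ it factors through $\varphi$. Therefore:
\begin{itemize}
\item[(HS)] $\varphi$ is injective on the primitives of $\bar H$, and a primitive of $H\otimes\Q$ with integral image under $\varphi$ lies in $H$.
\end{itemize}

In $K$-theory the class $\omega=-x\bar x=v^{-2}(L+L^{-1}-2)$ comes from the Euler class of the symplectic orientation of $KO$. So $KO\wedge MSp$ is a free $KO$-module on the monomials in the $b_i$. The initial term of its Adams--Novikov spectral sequence is $B[\eta]/(2\eta)$, where $B=\Z_{(2)}[v^{\pm2},b_1,b_2,\dots]$. On $B$ the differential is $d_3=\eta^3\,\partial/\partial(v^2)$. Let $\kappa:E\to B[\eta]/(2\eta)$ be the map induced by the unit of $KO$. It agrees with $\varphi$ on $E^0$, and $\kappa(u_0)=\eta$.

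\begin{lemma}\label{KO}
Let $\xi\in E^s$ with $s\ge1$, and write $\kappa(\xi)=\eta^sb$. Then $\rho(\xi)$ is primitive and $\varphi\rho(\xi)\equiv v^sb\pmod2$. In particular $\kappa(\xi)=0$ if and only if $\rho(\xi)=0$.
\end{lemma}

\begin{proof}
Write $\zeta_0^N\xi=u_0^sf$ by Theorem~\ref{chart}. Then $a_0^{2N}\rho(\xi)=a_0^s\rho(f)$, so $\rho(\xi)$ is primitive. Apply $\varphi$ to this equation and $\kappa$ to the previous one, and use $\varphi(a_0)=v$. The last assertion follows from (HS).
\end{proof}

\section{The action of the differential $d_3$}

We apply $\rho d_3$ to a series coefficient by coefficient. The first assertion below is the algebraic form of Roush's relation $\theta_{m}=0$ for odd $m\geq3$ (see \cite{Bak}).

\begin{theorem}\label{d3}
We have $\bar\alpha_m=0$ for odd $m\ge3$. Moreover $\rho(d_3\zeta_0)=a_0^3$, and in $\bar H[[y_1,y_2]]$
\begin{equation}\label{d3theta}
\rho(d_3\Theta_2)=y_-\alpha(y_+)+y_+\alpha(y_-)
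=\Theta_2\sum_{m\ \mathrm{even}}\bar\alpha_m\bigl(y_+^{m-1}+y_-^{m-1}\bigr).
\end{equation}
\end{theorem}

\begin{proof}
All coefficients in these identities are primitive in $\bar H$. By (HS) it suffices to check the identities after applying $\varphi$, modulo $2$. By Lemma~\ref{KO},
\[
\varphi\rho(d_3f)=v^3\,\partial\varphi(f)/\partial(v^2)\qquad(f\in E^0).
\]
As $\varphi(\zeta_0)\equiv v^2$, this gives the formula for $\zeta_0$.

We have $d\omega/d\ell=v^{-1}(L-L^{-1})\equiv v\omega$. Since $y=g(\omega)$, it follows that $\alpha(y)\equiv v\omega g'(\omega)$. Since $g''\equiv0$, the derivative of $\alpha$ with respect to $y$ is the constant $v$. This is the first assertion.

Define $\omega_i$ and $\omega_\pm$ by $y_i=g(\omega_i)$ and $y_\pm=g(\omega_\pm)$. Direct substitution gives
\[
\omega_++\omega_-=2\omega_1+2\omega_2+v^2\omega_1\omega_2,\qquad
\omega_+\omega_-=(\omega_1-\omega_2)^2 .
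\]
The product $\Theta_2=g(\omega_+)g(\omega_-)$ is a series in these two functions with coefficients in $\Z[b_1,b_2,\dots]$. The derivation $v^2\partial/\partial(v^2)$ annihilates the $b_i$ and $y_1,y_2$, and hence $\omega_1,\omega_2$. Modulo $2$ it sends $\omega_++\omega_-$ to itself and $\omega_+\omega_-$ to zero. So does the derivation $\omega_+\partial/\partial\omega_++\omega_-\partial/\partial\omega_-$. Therefore
\[
v^3\frac{\partial\Theta_2}{\partial(v^2)}\equiv
v\omega_+g'(\omega_+)g(\omega_-)+v\omega_-g'(\omega_-)g(\omega_+)
\equiv y_-\alpha(y_+)+y_+\alpha(y_-).
\]
The term with $m=1$ is divisible by $2$, which gives the second form of (\ref{d3theta}).
\end{proof}

Let $D\subset\bar H$ be the subring generated by $\rho(E^0)$ and the $\bar\alpha_m$. Put $c_1=\zeta_0$. For even $n\geq2$ let $c_n\in E^0$ be the coefficient of $y_1^{2n}y_2^n$ in $\Theta_2$.

\begin{corollary}\label{cubes}
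For $n=1$ and for even $n\geq2$ we have $\rho(d_3c_n)\equiv\bar\alpha_n^3$ modulo the ideal of $D$ generated by $\bar\alpha_1,\dots,\bar\alpha_{n-1}$.
\end{corollary}

\begin{proof}
Let $n$ be even and work modulo this ideal. By (\ref{theta}), $\Theta_1$ begins with $\bar\alpha_n^2(y_1y_2)^n$ and $\Theta_2$ begins with $(y_1+y_2)^2$. For even $m$ the power sum $y_+^{m-1}+y_-^{m-1}$ is $\Theta_1\Theta_2^{m/2-1}$ plus a combination of the terms $\Theta_1^{1+2i}\Theta_2^{m/2-1-i}$ with $i\geq1$. These terms have higher order. So (\ref{d3theta}) begins with $\bar\alpha_n^3(y_1y_2)^n(y_1+y_2)^n$.
\end{proof}

The classes $c_2$ and $c_4$ have dimensions $16$ and $40$. This agrees with the differentials $d_3(y_4)=U_2^3$ and $d_3(y_{10})=U_3^3$ in the notation of \cite{AV}.

\begin{theorem}\label{exact}
For every $j$ the module $\bigoplus_{s\ge3}E_4^s$ is $j$-null. For each $s\ge1$ the kernel and cokernel of $u_j:Z^s\to Z^{s+1}$ are $j$-null.
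\end{theorem}

\begin{proof}
By Corollary~\ref{cubes} and induction, every $\bar\alpha_m$ lies in the radical of the ideal of $D$ generated by the $\rho(d_3c_n)$. So there is a finite homogeneous sum $a_j^M=\sum g_n\rho(d_3c_n)$ with $g_n\in D$ and $M\ge3$. The squares $g_n^2$ lie in $\rho(E^0)$, and $E^3$ is a torsion group. Hence for large $e$ we have $g_n^{2^e}=\rho(G_n)$ with $G_n\in Z^0$. Put $m=3\cdot2^e$ and $X=\sum G_nc_n(d_3c_n)^{2^e-1}$. Then
\[
\rho(d_3X)=a_j^{2^eM}=\rho\bigl(\zeta_j^{2^{e-1}(M-3)}u_j^m\bigr).
\]
Multiply $X$ by a suitable large even power of $\zeta_j$ and use Theorem~\ref{chart}\,b). We obtain $X'\in E^{m-3}$ with $d_3X'=z_j^{N_0}u_j^m$ for some $N_0$.

Let $\xi\in Z^{s,w}$ with $s\ge3$. By Theorem~\ref{chart}\,a), $z_j^NX'\xi=u_j^m\xi'$ with $\xi'\in E^{s-3}$. Applying $d_3$ and then $\rho$ gives $\rho(z_j^{N+N_0}\xi-d_3\xi')=0$. So $z_j^{N'}(z_j^{N+N_0}\xi-d_3\xi')=0$. Both $N$ and $N'$ are bounded by a polynomial in $s+\log_2(w+2)$. This proves the first assertion.

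The kernel of $u_j$ lies in the kernel of $\rho$. If $\xi\in Z^{s+1}$ and $z_j^N\xi=u_j\xi'$, then $\rho(d_3\xi')=0$, so $z_j^{N'}\xi'$ is a cycle. The exponents are bounded as before.
\end{proof}

\section{Higher differentials}

\begin{lemma}\label{rescubes}
$\res(d_3c_{2^j})\equiv u_j^3\pmod{u_0,\dots,u_{j-1}}$.
\end{lemma}

\begin{proof}
Represent $d_3c_{2^j}\in E^{3,3w_j}$ by a normalized cobar cocycle. This is a polynomial over $H$ in the coefficients of three composable strict isomorphisms, and each monomial involves all three. Let $\lambda$ be the coefficient of the product of their three coefficients of weight $w_j$.

Evaluate the cocycle on automorphisms whose coefficients of positive weight below $w_j$ vanish. For reasons of weight, only the monomial just named contributes. By Lemma~\ref{ray}\,a) this applies to $\bar x$ modulo $(a_0,\dots,a_{j-1})$, and gives $\lambda a_j^3$. So $\lambda$ is odd by Corollary~\ref{cubes} and Lemma~\ref{ray}\,a). It also applies to $t(x)$ modulo $(t_1,\dots,t_j)$, and gives $\lambda u_j^3$.
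\end{proof}

\begin{theorem}\label{logbound}
Let $d\ge1$ and $k=\lfloor\log_2(d+3)\rfloor-2$. Every nonzero element of $MSp_d$ has Adams--Novikov filtration at most $2k+2$. Every differential $d_r$ with $r>2k+3$ and target in dimension $d$ is zero.
\end{theorem}

\begin{proof}
We use the filtered model of the spectral sequence \cite{Le,GIKR}. The spectra
\[
\mathbf R^w=\operatorname{Tot}\,\tau_{\ge2w}\bigl(MU^{\wedge(\bullet+1)}\wedge MSp\bigr)
\]
form a complete filtered commutative ring spectrum $\mathbf R$ with colimit $MSp$. Write $\pi_{d,w}\mathbf R=\pi_d\mathbf R^w$, and let $\tau$ be the structure map, which lowers $w$ by one. The cofibre $\mathbf R/\tau$ is the cobar complex, so $\pi_{d,w}(\mathbf R/\tau)=E^{2w-d,w}$. The $r$-th differential of this filtered spectrum is the Adams--Novikov differential $d_{2r+1}$. The cobar complex $C(M)$ of a comodule $M$ is a module over $\mathbf R/\tau$.

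Let $\gamma_j\in\pi_{*,*}\mathbf R$ be the image of $c_{2^j}$ under the boundary map $\partial$ of this cofibre sequence. Then $\tau\gamma_j=0$, and $\gamma_j$ reduces to $\pm d_3c_{2^j}$ modulo $\tau$. Let $\mathbf K$ be the tensor product over $\mathbf R$ of the cofibres $\mathbf R/\gamma_j$ for $0\le j\le k$. The map $\tau$ extends over each $\mathbf R/\gamma_j$. Hence $\tau^{k+1}:\mathbf R\to\mathbf R$ factors through the inclusion $\mathbf R\to\mathbf K$.

By Lemma~\ref{rescubes}, the elements $\res(d_3c_{2^j})$ for $j\le k$ generate an ideal with radical $(u_0,\dots,u_k)$. So they form a regular sequence in $\Ext(\mathcal O)=\F_2[u_0,u_1,\dots]$. The homotopy of $\mathbf K\otimes_{\mathbf R}C(\mathcal O)$ is the quotient by this sequence. It has the same bigraded Poincar\'e series as
\[
\F_2[u_0,u_1,\dots]/(u_0^3,\dots,u_k^3).
\]
The class $u_{k+1}$ has dimension $2^{k+3}-3>d$. So in dimensions at most $d$ this quotient vanishes in filtrations above $2k+2$.

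A shift $\mathcal O[w']$ raises dimensions and preserves filtrations. By Lemma~\ref{devissage}\,b) the same vanishing holds for $\mathbf K\otimes_{\mathbf R}C(\bar H)$. By Nakayama's lemma it holds for $\mathbf K/\tau$. By completeness, $\pi_{d,w}\mathbf K=0$ when $2w-d>2k+2$. We conclude that
\[
\tau^{k+1}\pi_{d,w}\mathbf R=0\qquad\text{when }2w-d>2k+2 .
\]

This proves the first assertion. Suppose that a class $\xi$ of dimension $d+1$ survives to $E_{2r+1}$, with $r\ge k+2$. Then $\partial\xi=\tau^{r-1}\xi'$, where $\xi'$ has dimension $d$ and filtration at least $2r+1$. So $\partial\xi=0$, and $\xi$ is a permanent cycle.
\end{proof}

\chapter{Estimates of size}

\section{Modules over a polynomial ring}

Fix $J\ge1$ and put $S=\Z_{(2)}[z_1,\dots,z_J]$. The class $z_0$ is omitted on purpose. Constants may depend on $J$. We consider bigraded $S$-modules that vanish for $s<0$ and for $w<0$, and are finitely generated over $\Z_{(2)}$ in each bidegree. Let $\mu$ denote the minimal number of generators over $\Z_{(2)}$. In a Koszul complex, the generator belonging to $z_j^n$ has the weight $n|z_j|$ of $z_j^n$.

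\begin{definition}
a) A module $M$ is \emph{null} if it is $j$-null for all $1\le j\le J$.

b) It is \emph{small} if for every $c$ there is $C$ such that
\[
\mu(M^{s,w})\le C(\log w)^C\,w^{4-J/2}e^{\pi\sqrt{w/3}}
\qquad\text{for }w\ge3,\ s\le2\log_2w+c .
\]

c) It is \emph{$j$-regular} if the direct sum of the Koszul homology modules $H_i(z_1^{n_1},\dots,z_r^{n_r};M)$, over all $i\ge1$, $r\le J$ and $n_1,\dots,n_r\ge1$, is $j$-null. It is \emph{regular} if it is $j$-regular for all $1\le j\le J$.

d) It is \emph{tame} if it is regular and $M/(z_1,\dots,z_J)M$ is small.
\end{definition}

Small modules are closed under submodules, quotients and extensions. None of these notions is affected by a fixed shift of bidegree. All Koszul homology of a $j$-null module is $j$-null, uniformly in the exponents. So a map with $j$-null kernel and cokernel preserves $j$-regularity.

The next lemma is a quantitative form of a standard argument about generalized Cohen--Macaulay modules; compare \cite{SV}.

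\begin{lemma}\label{key}
Let $M$ be tame. Then every null submodule and every null quotient of $M$ is small. Also $H_i(z_1,\dots,z_J;M)$ is small for every $i$.
\end{lemma}

\begin{proof}
Fix $(s,w)$ with $s\le2\log_2w+c$, and let $n$ be an integer bounded by a fixed power of $\log w$. The module $M/(z_1^n,\dots,z_J^n)M$ has a filtration with $n^J$ factors. Each is a quotient of $M/(z_1,\dots,z_J)M$, shifted up in weight by $O(n)$. So in bidegree $(s,w)$ it satisfies the bound in the definition of smallness. This settles null quotients.

Let $0\le r\le J$, and let $T$ be a null submodule of $M_r=M/(z_1,\dots,z_r)M$. For $r\le l\le J$ put $I_l=(z_1,\dots,z_r,z_{r+1}^n,\dots,z_l^n)$. We show that $T^{s,w}$ embeds in $M/I_JM$ for a suitable $n$ of the above size. It will follow that $T$ is small.

Choose $b$, bounded by a power of $\log w$, so that every $z_l^b$ kills $T^{s,w}$. Suppose that $m\in M^{s,w}$ represents an element of $T$ and lies in $I_lM$, where $l>r$. Write $m\equiv z_l^nm'$ modulo $I_{l-1}M$. Then $z_l^{n+b}m'\in I_{l-1}M$. The kernel of $z_l^{n+b}$ on $M/I_{l-1}M$ is a quotient of
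\[
H_1(z_1,\dots,z_r,z_{r+1}^n,\dots,z_{l-1}^n,z_l^{n+b};M),
\]
and $m'$ comes from a class of weight $w+b|z_l|$. By regularity, $z_l^Nm'\in I_{l-1}M$, where $N$ is bounded by a power of $\log w$ and does not depend on $n$. Choose $n\ge N$ for all $l$. Then $m\in I_{l-1}M$. By descending induction $m\in I_rM$, which proves the embedding. The case $r=0$ settles null submodules.

Finally we show by induction on $r$ that $H_i(z_1,\dots,z_r;M)$ is small for $i\ge1$. The module $H_i(z_1,\dots,z_{r+1};M)$ is an extension of the kernel of $z_{r+1}$ on $H_{i-1}(z_1,\dots,z_r;M)$ by a quotient of $H_i(z_1,\dots,z_r;M)$. Only the kernel for $i=1$ is not covered by induction. It is a submodule of $M_r$, and it is null by regularity. So it is small.
\end{proof}

\begin{lemma}\label{complex}
a) A regular quotient of a tame module is tame. The kernel of a surjection between tame modules is tame.

b) Let $M$ be tame, with an $S$-linear homogeneous differential that raises $s$ by $e>0$. Suppose that the part of its cohomology with $s\ge e$ is regular. Then the cycles and the cohomology are tame.
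\end{lemma}

\begin{proof}
Part a) follows from Lemma~\ref{key} and the long exact sequence of Koszul homology.

For b), let $B$ be the boundaries, $\mathcal H$ the cohomology, and $Q=M^{\ge e}/B$. There are exact sequences
\[
0\to\mathcal H^{\ge e}\to Q\to B^{\ge2e}\to0,\qquad 0\to B\to M^{\ge e}\to Q\to0 .
\]
Let $i\ge1$. By the second sequence, if the $(i+1)$-st Koszul homology of $Q$ is null, so is the $i$-th Koszul homology of $B$. By the first, so is the $i$-th Koszul homology of $Q$. These statements are uniform in the exponents. Koszul homology vanishes above degree $J$, so descending induction shows that $Q$ and $B$ are regular. They are tame by a), being quotients of tame modules. The cycles and $\mathcal H^{\ge e}$ are the kernels of $M\to B$ and $Q\to B^{\ge2e}$. For $s<e$ the cohomology equals the cycles.
\end{proof}

\section{Application to the spectral sequence}

\begin{theorem}\label{small}
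The modules $E$ and $Z$ are tame. The module $\bigoplus_{s\ge3}E_4^s$ is small, and so is the kernel of $\rho$ on $\bigoplus_{s\ge1}E^s$.
\end{theorem}

\begin{proof}
\emph{1. The complex $K$ is tame.} By Lemma~\ref{ray}\,a), the sequence $2,z_1,\dots,z_J$ is regular on $V$. Since $V$ has no higher cohomology, induction shows that the successive quotients have none, and that the sequence is regular on $\Omega$. So $\Omega$ is free over $S$, and $K$ is regular.

Rationally, $\Omega$ is free over $MSp_*\otimes\Q$ on the square-free monomials in the $h_j$. So a basis of $\Omega$ over $S$ is counted by the series
\[
G(q)=\prod_{i\ge1}(1-q^{2i})^{-1}\prod_{j\ge0}(1+q^{w_j})\prod_{j=1}^J(1-q^{|z_j|}),
\]
whose coefficients are nonnegative. Put $q=e^{-\theta}$ with $\theta=\pi/\sqrt{12w}$. The first product is at most $e^{\pi^2/(12\theta)}$. The second is at most $1/(1-q)$, because $w_j\ge2^j$. The third is $O(\theta^J)$. So every coefficient of $G$ in weight at most $w$ is bounded by
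\[
q^{-w}G(q)=O\bigl(w^{1/2-J/2}e^{\pi\sqrt{w/3}}\bigr).
\]
At most $\log_2(w+1)$ of the $u_j$ have weight $\le w$. They form at most $2^s(w+1)$ monomials of degree $s$, which is $O(w^3)$ for $s\le2\log_2w+c$. Hence $K$ is tame.

\emph{2. The module $E$ is regular.} Fix $j$. By (\ref{ses}), and because $w_j$ is odd, the part of $\Ext^0(V_j)$ of even weight is $E^0$. By Lemma~\ref{retract}, multiplication by $\zeta_j^k$ on $E^0$ factors $S$-linearly through the even part of $\Ext^0(V_{\le k})$. In weights below $w_{k+1}$ this is the even part of $\Omega$, a free $S$-module. So in these weights $\zeta_j^k$ kills all higher Koszul homology of $E^0$ and of $E^0/2$. Thus both are $j$-regular. For $s\ge1$, the module $E^s$ contains $u_j^sE^0\cong(E^0/2)[sw_j]$, and the sum over $s$ of the quotients is $j$-null. So $E$ is $j$-regular.

\emph{3. Conclusion.} Lemma~\ref{complex}, applied to $K$, shows that $E$ is tame. By Theorem~\ref{exact}, $\bigoplus_{s\ge3}E_4^s$ is null and hence regular. Lemma~\ref{complex}, applied to $(E,d_3)$, shows that $Z$ and $E_4$ are tame. The two remaining assertions concern null submodules of tame modules, so they follow from Lemma~\ref{key}.
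\end{proof}

\chapter{Proof of the Main Theorem}

\section{The number of cycles}

For $s\ge1$ let $\varepsilon(s,w)$ and $\chi(s,w)$ be the lengths of $E^{s,w}$ and $Z^{s,w}$. For functions of $w$, write $A\approx A'$ if
\[
A-A'=O\bigl(w^{6-J/2}p(\lfloor w/2\rfloor)\bigr).
\]
Recall that $p(\lfloor w/2\rfloor)$ has the order of magnitude of $w^{-1}e^{\pi\sqrt{w/3}}$. By Theorem~\ref{chart}\,c), the length of a subquotient of $E^{s,w}$ with $s\geq1$ is $O(\log w)$ times its number of generators. So small subquotients have length $\approx0$. This remains true after summing over $O(\log w)$ bidegrees $(s,w')$ with $1\le s\le2\log_2w+c$ and $w'=w+O(\log w)$.

\begin{lemma}\label{relations}
For each fixed $s\ge1$:

a) $\varepsilon(s+2,w)\approx\varepsilon(s,w)$, and $\varepsilon(2,w)\approx p(w/2)$ for even $w$;

b) $\chi(s+4,w)\approx\chi(s,w)$;

c) $\chi(s,w)+\chi(s+3,w+1)\approx\varepsilon(s,w)$;

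d) $\sum_{I\subset\{1,\dots,J\}}(-1)^{|I|}\chi\bigl(s+|I|,\,w+\sum_{j\in I}w_j\bigr)\approx0$.
\end{lemma}

\begin{proof}
By Theorem~\ref{small}, in a) and b) we may replace the groups by their images under $\rho$. Suppose that $M,M'\subset\bar H$ are quotients of tame modules, and that for each $j$ they have a common submodule with $j$-null quotients. Then $(M+M')/M$ and $(M+M')/M'$ are null quotients of tame modules. They are small by Lemma~\ref{key}, so $\dim M^w\approx\dim M'^w$.

For $s\ge0$, the modules $\rho(E^s)$ and $\rho(E^{s+2})$ have the common submodule $a_j^{s+2}\rho(E^0)$. The quotients are $j$-null by Theorem~\ref{chart}. This gives a), since $\rho(E^0)=E^0/2$.

The modules $\rho(Z^s)$ and $\rho(Z^{s+4})$ have the common submodule
\[
\rho(\zeta_j^2z_jZ^s)=\rho(u_j^4z_jZ^s).
\]
The first quotient is killed by $z_j^3$, by the choice of $z_j$. The second is $j$-null by Theorem~\ref{exact}. This gives b).

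Part c) says that the boundaries and the cycles in filtration $s+3$ have approximately the same length. This is the smallness of $E_4^{s+3}$.

For d), consider the Koszul complex of the commuting operators $u_1,\dots,u_J$:
\[
\mathcal K(s)=\Bigl[Z^s\to\bigoplus_jZ^{s+1}\to\cdots\to Z^{s+J}\Bigr].
\]
Multiplication by $u_j$ is a null-homotopic chain map $\mathcal K(s)\to\mathcal K(s+1)$. Its kernel and cokernel are $j$-null by Theorem~\ref{exact}. So the cohomology of $\mathcal K(s)$ is $j$-null for every $j$. It is tame by Lemma~\ref{complex}, and therefore small. The sum in d) is its Euler characteristic.
\end{proof}

Put $\hat p(w)=\tilde p(w/2)$, and let $T$ be the operator that replaces $w$ by $w+1$. By definition $(1+T)\Psi=\hat p$. The $r$-th derivative of $\hat p$ is $O(w^{-r/2}\hat p)$, so $(1-T)^r\hat p$ satisfies the same bound. This function equals $(1+T)(1-T)^r\Psi$. Summing over the preceding values of $w$, we obtain
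\begin{equation}\label{smooth}
(1-T)^r\Psi=O(w^{1-r/2}\hat p).
\end{equation}

\begin{theorem}\label{count}
For each fixed $s\ge1$ and $w\equiv s\pmod2$ we have $\chi(s,w)\approx\Psi(w)$.
\end{theorem}

\begin{proof}
Let $Q(T)=\prod_{j=1}^J(1-T^{w_j})$. It is divisible by $(1-T)^J$, so $Q(T)\hat p\approx0$ and $Q(T)\Psi\approx0$.

Define $\varepsilon(w)=\varepsilon(s,w)$, where $s\in\{1,2\}$ has the parity of $w$. All $w_j$ are odd, so parts a), c) and d) of Lemma~\ref{relations} give $Q(T)\varepsilon\approx0$. Thus $A=\varepsilon-\hat p$ satisfies $Q(T)A\approx0$. By part a), $A\approx0$ for even $w$. This means that $(-1)^wA\approx-A$, and therefore $Q(-T)A\approx0$ as well. The roots of $Q(T)$ are roots of unity of odd order, and those of $Q(-T)$ have even order. So the two polynomials are coprime in $\Q[T]$, and $A\approx0$ for all $w$.

Now put $R(s,w)=\chi(s,w)-\Psi(w)$ for $w\equiv s\pmod2$. By part c), $R(s+3,w+1)\approx-R(s,w)$. For $j\ge1$ we have $3w_j\equiv1\pmod4$. So part b) gives
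\[
R(s+1,w+w_j)\approx R(s+3w_j,w+w_j)\approx-R(s,w).
\]
The relation d) holds for $R$, since $Q(T)\Psi\approx0$. It now reads $2^JR(s,w)\approx0$.
\end{proof}

\section{The cobordism groups}

The groups $E^{s,w}$, $Z^{s,w}$ and $E_4^{s,w}$ do not depend on $J$, and $J$ is arbitrary. Hence all the errors above are negligible.

By Theorem~\ref{logbound}, only filtrations $s\le2\log_2d+O(1)$ contribute to $MSp_d$. Their weights are $d/2+O(\log d)$. The same bounds hold for the targets of nonzero differentials from filtrations $0$, $1$ and $2$ in dimension $d$. No differential enters these three filtrations. Theorem~\ref{small} therefore gives the following facts.
\begin{enumerate}
\item The subgroup of $MSp_d$ of filtration at least $3$ is negligible.
\item For $s\le2$, the group $E_\infty^{s,w}$ is a subgroup of $Z^{s,w}$ with negligible quotient.
\item For $s=1,2,3$, the kernel of $\rho$ on $E^{s,w}$ is negligible. When $w\not\equiv s\pmod2$, this kernel is all of $E^{s,w}$.
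\end{enumerate}

\emph{Proof of (i).} Torsion elements have positive filtration. Up to a negligible subgroup, $\Tors MSp_d$ is therefore $E_\infty^{s,w}$, where $(s,w)$ is given by
\[
\begin{array}{c|cccc}
d&4n&4n+1&4n+2&4n+3\\ \hline
(s,w)&(2,2n+1)&(1,2n+1)&(2,2n+2)&(1,2n+2)
\end{array}
\]
The first and last cases are negligible by fact 3. In the other two, Theorem~\ref{count} shows that $MSp_d$ has length $\Psi(w)$, up to a negligible error.

The composite $\Tors MSp_d\to E^{s,w}\xrightarrow{\rho}\bar H$ has negligible kernel $N_d$, and its target is an $\F_2$-vector space. So $2\Tors MSp_d$ is negligible. For $d=4n+1$ and $d=4n+2$, write $MSp_d=(\Z/2)^{\beta_d}\oplus T_d$, where $T_d$ has no summand of order two. The length of $T_d$ is at most twice that of $2T_d$. Hence $T_d$ and $\beta_d-\Psi(w)$ are negligible.

It remains to derive the simplified formulas. Put $A(w)=\Psi(w)-\frac12\hat p(w-\frac12)$. Taylor's formula gives $(1+T)A=O(\hat p/w)$, and (\ref{smooth}) gives $(1-T)^4A=O(\hat p/w)$. The two polynomials are coprime, so $A=O(\hat p/w)$.

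\emph{Proof of (ii).} The Hurewicz map is rationally injective, so its kernel consists of torsion. A torsion element outside $N_d$ is detected by a class $\xi\in E^s$ with $s\in\{1,2\}$ and $\rho(\xi)\ne0$. By Lemma~\ref{KO}, $\kappa(\xi)\neq0$. No differential can hit this class, so the element is nonzero in $KO_d(MSp)$. Thus the kernel lies in $N_d$.

The group $KO_{4n}(MSp)$ is torsion free. Let $Y\subset MSp_{4n}\otimes\Q$ consist of the classes that are integral in it. The torsion of the cokernel is $Y/E_\infty^{0,2n}$. By (HS), $Y\subset E^{0,2n}$. For $f\in Y$ the class $\kappa(f)$ is a permanent cycle, so $\rho(d_3f)=0$ by Lemma~\ref{KO}. By fact 3, $Y/(Y\cap Z^{0,2n})$ is negligible. By fact 2, so is $(Y\cap Z^{0,2n})/E_\infty^{0,2n}$.

\emph{Proof of (iii).} The map $H\to MU_*(MU)$ is a split monomorphism of abelian groups. Hence a class in $MSp_{4n}\otimes\Q$ is integral in $MU_{4n}$ exactly when it lies in $E^{0,2n}$. The torsion of the cokernel is therefore $E^{0,2n}/E_\infty^{0,2n}$. By fact 2, its length differs negligibly from that of $d_3(E^{0,2n})$. By Theorem~\ref{small}, this differs negligibly from $\chi(3,2n+1)$. Theorem~\ref{count} completes the proof. \qed

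\chapter*{Table}
\addcontentsline{toc}{chapter}{Table}

Table 1. The lengths of the finite groups $MSp_d$, taken from Table~18 of \cite{AV}, and the leading terms in the Main Theorem. The table is not used in the proofs.
\[
\begin{array}{|c|c|c|c|c|c|c|}\hline
n&p(n)&MSp_{4n+1}&\frac12\tilde p(n+\frac14)&MSp_{4n+2}&\frac12\tilde p(n+\frac34)&MSp_{4n+3}\\ \hline
8&22&12&11.8&16&13.9&0\\
9&30&17&16.4&19&19.2&1\\
10&42&23&22.5&29&26.2&0\\
11&56&31&30.5&36&35.4&3\\
12&77&41&41.0&48&47.3&0\\ \hline
\end{array}
\]

\renewcommand{\bibname}{References}
\end{document}
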